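\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\sH}{\mathsf H}

\title{The inverse problem for algebras of holomorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which graded algebras occur as the algebra of holomorphic forms of a smooth complex projective variety. On the numerical side, we determine all possible Hodge numbers $(h^{1,0},\dots,h^{n,0})$ of $n$-folds of Albanese dimension at most one. In particular, every sequence with $h^{1,0}\le2$ occurs, and on a simply connected $n$-fold if $h^{1,0}=0$; the bound $2$ is sharp. On the multiplicative side, we realise, after rescaling degrees, every finite-dimensional monomial algebra with arbitrary cyclotomic linear relations imposed on its maximal monomials. In the other direction, the algebra of holomorphic forms is always defined over a CM field.
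\end{abstract}

\maketitle

\section*{Introduction}

The holomorphic forms on a smooth complex projective variety $X$ are among its oldest birational invariants. They make up a finite-dimensional graded-commutative algebra, called the holomorphic algebra in \cite{Cat}. Its complex conjugate
\[
\sH(X):=\bigoplus_p H^p(X,\cO_X)
\]
is the homological unit of Abuaf \cite{Abu}, who conjectures that it is a derived invariant. Conjugating $X$ exchanges the two algebras, so it makes no difference which of them we try to prescribe.

Prescribing the dimensions $h^{p,0}$ is the birational part of the construction problem for Hodge numbers; see \cite{Sim}. Schreieder \cite{Sch} used quotients of products of curves to prescribe the Hodge numbers in a single weight, and also those below the middle row, under hypotheses which restrict the outer numbers $h^{p,0}$. Paulsen and Schreieder \cite{PS} solved the construction problem modulo any integer, and so showed that the Hodge numbers satisfy no unexpected polynomial relations, answering a question of Koll\'ar. A solution modulo integers says nothing about inequalities. These do exist for irregular varieties, from the Castelnuovo--de Franchis inequality to those of Lazarsfeld and Popa \cite{LP}. To our knowledge, it was not known whether $h^{2,0},\dots,h^{n,0}$ can be prescribed simultaneously on a regular $n$-fold.

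Less is known about the multiplication. Krug \cite{Kru} studied the realisation of $\C[x]/x^{n+1}$ by varieties with trivial canonical bundle. He used diagonal subgroups acting on products to remove unwanted classes, and observed that symmetric powers of Calabi--Yau varieties give truncated polynomial algebras. We use both ideas in Section \ref{sec:alg}. The principle that Hodge structures constrain the underlying cohomology algebra is due to Voisin \cite{Voi}.

It is easy to produce the forms one wants on a product of varieties. The difficulty is to remove all the others, and in particular the unwanted products. In this paper we do so by choosing a finite group acting on the product so that every unwanted class has a vanishing K\"unneth factor.

\subsection*{Summary of main results}
Write $P_X(t)=\sum_p h^{p,0}(X)\,t^p$. Our first result solves the numerical problem in Albanese dimension at most one.

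\begin{thm*}[\ref{thm:regular} \& \ref{thm:curve}]
Let $n\ge2$.
\begin{enumerate}
\item For all integers $h_2,\dots,h_n\ge0$ there is a simply connected smooth projective $n$-fold with $P_X=1+h_2t^2+\dots+h_nt^n$.
\item The polynomials $P_X$ of smooth projective $n$-folds whose Albanese image is a curve of genus $q\ge1$ are exactly
\[
(1+qt)\Bigl(1+\sum_{j=2}^{n-1}a_jt^j\Bigr)+\sum_{p=2}^nb_pt^p,
\]
where $a_j,b_p\ge0$ are integers and each $b_p$ is zero or at least $q-1$.
\end{enumerate}
\end{thm*}

It follows that the numbers $h^{2,0},\dots,h^{n,0}$ are unconstrained for $h^{1,0}=q$ if and only if $q\le2$; see Corollary \ref{cor:sharp}.

For a graded algebra $B$, let $B\langle N\rangle$ be the same algebra with all degrees multiplied by $N$. We call $B$ \emph{almost monomial} if it is obtained from a finite-dimensional graded-commutative monomial algebra by imposing linear relations on the maximal monomials; see Definition \ref{dfn:am}. This class contains all monomial algebras and all algebras with $B_+^3=0$.

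\begin{thm*}[\ref{thm:alg} \& \ref{thm:CM}]
If $B$ is an almost monomial algebra over a cyclotomic field, then there are an odd integer $N$ and a smooth projective variety $X$ with
\[
\sH(X)\simeq B_\C\langle N\rangle.
\]
On the other hand, for every smooth projective $X$, the graded algebra $\sH(X)$ is defined over a CM number field.
\end{thm*}

For example, every projective scheme over a cyclotomic field is the locus $\{[\omega]:\omega^m=0\}$ in some space $\PP H^0(X,\Omega^p_X)$, whereas the elliptic curve with $j=\sqrt[3]2$ is not; see Corollary \ref{cor:murphy}.

We do not determine the Hodge numbers in higher Albanese dimension, nor the exact class of algebras which occur. Section \ref{sec:open} says what remains.

\section{Preliminaries}

Varieties are complex, projective and irreducible. Graded algebras are finite-dimensional, graded-commutative and non-negatively graded, with the ground field in degree zero.

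\subsection{Finite quotients}
Let a finite group $\Gamma$ act on a smooth variety $Z$, and let $X$ be a smooth variety birational to $Z/\Gamma$. Quotient singularities are rational and $\sH$ is a birational invariant, so there is an isomorphism of graded algebras
\begin{equation}\label{eq:inv}
\sH(X)\simeq\sH(Z)^\Gamma.
\end{equation}
We also have $\pi_1(X)\simeq\pi_1(Z/\Gamma)$ by \cite[Theorem 7.8]{Kol93}. If $\Gamma$ has a fixed point, then $\pi_1(Z)\to\pi_1(Z/\Gamma)$ is surjective, because loops lift to loops at that point.

\subsection{Double covers}
Let $C$ be a smooth curve of genus $q$ and $f\in\C(C)^*$. If $f$ is a square, put $\sH(C,f)=\sH(C)$. Otherwise, let $\sH(C,f)$ be the anti-invariant part of $\sH$ of the double cover defined by $\sqrt f$. In the second case, $\sH(C,f)$ is concentrated in degree one, and the Hurwitz formula gives
\begin{equation}\label{eq:hur}
\dim\sH(C,f)=q-1+r/2,
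\end{equation}
where $r$ is the number of points at which $f$ has odd order. Every even $r>0$ occurs, since divisor classes of even degree are divisible by two. If $q\ge1$ then $r=0$ occurs as well, using a non-trivial $2$-torsion line bundle.

\begin{lem}\label{lem:kummer}
Let $C_0,\dots,C_{n-1}$ be smooth curves. For $\gamma$ in a finite set $J$, let $F_\gamma=\prod_if_{\gamma,i}$ with $f_{\gamma,i}\in\C(C_i)^*$. Put $f_{S,i}=\prod_{\gamma\in S}f_{\gamma,i}$ for $S\subset J$, and suppose that for each $S\neq\emptyset$ some $f_{S,i}$ is not a square. If $X$ is a smooth model of the field $\C(\prod C_i)(\sqrt{F_\gamma}:\gamma\in J)$, then
\[
\sH(X)\simeq\bigoplus_{S\subset J}\ \bigotimes_{i=0}^{n-1}\sH(C_i,f_{S,i}).
\]
The product of the summands for $S$ and $S'$ lies in the summand for their symmetric difference.
\end{lem}

\begin{proof}
Let $M_i\subset\C(C_i)^*/\C(C_i)^{*2}$ be generated by the $f_{\gamma,i}$, and let $\tilde C_i\to C_i$ be the associated Kummer cover. Its Galois group has character group $M_i$, and the eigenspace decomposition is $\sH(\tilde C_i)=\bigoplus_{f\in M_i}\sH(C_i,f)$. By hypothesis, $S\mapsto(f_{S,i})_i$ embeds $(\Z/2)^J$ in $\prod M_i$. If $\Gamma$ is the annihilator of the image, then $X$ is birational to $(\prod\tilde C_i)/\Gamma$. Now use \eqref{eq:inv} and the K\"unneth formula.
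\end{proof}

\subsection{Extending partial automorphisms}
A \emph{finite relational structure} is a finite set $\Omega$ together with finitely many subsets $R_i\subset\Omega^{n_i}$. A subset $\Omega_0\subset\Omega$ carries the \emph{induced} structure given by the sets $R_i\cap\Omega_0^{n_i}$. We need the following theorem of Herwig, which generalises a theorem of Hrushovski on graphs.

\begin{thm}[\cite{Her}]\label{thm:herwig}
Every finite relational structure $\Omega_0$ is an induced substructure of a finite relational structure $\Omega$ such that every isomorphism between induced substructures of $\Omega_0$ extends to an automorphism of $\Omega$.
\end{thm}

\section{Outer Hodge Numbers}

\subsection{Multiquadratic covers of products of curves}
Consider the three quartics
\[
\phi_k(x)=\prod_{1\le i\le5,\ i\ne k}(x-i),\qquad k=1,2,3.
\]
By \eqref{eq:hur}, each $\sH(\PP^1,\phi_k)$ is one-dimensional. Modulo squares, $\phi_k\phi_l$ is $(x-k)(x-l)$ for $k\ne l$, and $\phi_1\phi_2\phi_3$ is $(x-4)(x-5)$. Therefore
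\begin{equation}\label{eq:kill}
\sH(\PP^1,\phi)=0\quad\text{if $\phi$ is a product of two or three distinct $\phi_k$.}
\end{equation}

\begin{prop}\label{prop:construct}
Let $n\ge2$ and $q\ge0$. Let $a_2,\dots,a_{n-1}$ and $b_2,\dots,b_n$ be non-negative integers such that each $b_p$ is zero or at least $q-1$. Then there is a smooth $n$-fold $X$, with a surjective morphism to a curve of genus $q$, such that
\begin{equation}\label{eq:P}
P_X=(1+qt)\Bigl(1+\sum_{j=2}^{n-1}a_jt^j\Bigr)+\sum_{p=2}^nb_pt^p.
\end{equation}
\end{prop}

\begin{proof}
Let $C_0$ have genus $q$, let $C_1=\dots=C_{n-1}=\PP^1$, and write $x_i$ for a point of $C_i$. For each non-zero $a_j$ and $b_p$, use \eqref{eq:hur} to choose non-squares $u_j\in\C(C_1)$ and $v_p\in\C(C_0)$ with
\[
\dim\sH(C_1,u_j)=a_j\qquad\text{and}\qquad\dim\sH(C_0,v_p)=b_p.
\]
Let $J$ consist of a symbol $\alpha_j$ for each non-zero $a_j$ and a symbol $\beta_p$ for each non-zero $b_p$. We call the subscript the \emph{level} of the symbol. Define
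\begin{align*}
F_{\alpha_j}&=u_j(x_1)\,\phi_3(x_2)\cdots\phi_3(x_{j-1})\,\phi_1(x_j)&&(2\le j\le n-1),\\
F_{\beta_p}&=v_p(x_0)\,\phi_3(x_2)\cdots\phi_3(x_{p-1})\,\phi_2(x_p)&&(2\le p\le n-1),\\
F_{\beta_n}&=v_n(x_0)\,\phi_3(x_2)\cdots\phi_3(x_{n-1})\,\phi_2(x_1).
\end{align*}
We compute the summands in Lemma \ref{lem:kummer}.

The empty set contributes $1+qt$. The function $F_{\alpha_j}$ involves $j$ of the curves, not including $C_0$, so $\{\alpha_j\}$ contributes $(1+qt)a_jt^j$. The function $F_{\beta_p}$ involves $p$ of the curves, including $C_0$, so $\{\beta_p\}$ contributes $b_pt^p$.

Now let $|S|\ge2$. List the levels of the elements of $S$ in non-increasing order, with repetitions, and let $i$ be the second entry. At most one symbol has level $n$, so $2\le i\le n-1$. In the variable $x_i$, the symbols $\alpha_i$ and $\beta_i$ contribute $\phi_1$ and $\phi_2$, symbols of higher level contribute $\phi_3$, and symbols of lower level contribute $1$. The set $S$ has at least two elements of level $\ge i$, and at most one of level $>i$. Hence $f_{S,i}$ is a product of two or three distinct $\phi_k$, and the summand vanishes by \eqref{eq:kill}.

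We have also found a non-square $f_{S,i}$ for each $S\ne\emptyset$, so the lemma applies and gives \eqref{eq:P}. Finally, we may choose the model $X$ so that it maps to $\prod C_i$, and hence onto $C_0$.
\end{proof}

\begin{thm}\label{thm:regular}
For all $n\ge2$ and $h_2,\dots,h_n\ge0$ there is a simply connected smooth $n$-fold $X$ with $P_X=1+\sum_{p=2}^nh_pt^p$. One can arrange that all products of elements of positive degree in $\sH(X)$ vanish.
\end{thm}

\begin{proof}
Apply the construction with $q=0$, $a_j=0$ and $b_p=h_p$. Take the $v_p$ to be squarefree polynomials of degree $2h_p+2$ with pairwise disjoint sets of roots. The statement on products follows from the last sentence of Lemma \ref{lem:kummer}.

To compute $\pi_1$, we adjoin the roots $\sqrt{F_{\beta_p}}$ in increasing order of $p$, and adjoin the variables as they are needed. Adjoining a variable does not change the fundamental group of a smooth model. The variable $x$ in the factor $\phi_2(x)$ of $F_{\beta_p}$ does not occur in the earlier functions. So it suffices to consider a step
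\[
L\subset L(x)\bigl(\sqrt{F'\phi_2(x)}\bigr),\qquad F'\in L,
\]
where $L$ has a simply connected smooth model.

A root of $v_p(x_0)$ defines a divisor over which the earlier extensions are unramified. Thus $F'$ has odd order along a divisorial valuation of $L$. Let $W$ be a smooth model of $L(\sqrt{F'})$ on which the covering involution $\iota$ is regular. The valuation ramifies, so its centre on $W$ is fixed pointwise; choose a fixed point $w_0$. Let $E$ be the elliptic curve $y^2=\phi_2(x)$, with covering involution also denoted by $\iota$, and choose a fixed point $e_0$.

The new field is the function field of $(W\times E)/\iota$. The fundamental group of this quotient is generated by the images of $\pi_1(W\times\{e_0\})$ and $\pi_1(\{w_0\}\times E)$. These maps factor through $\pi_1(W/\iota)$ and $\pi_1(E/\iota)$, which are both trivial.
\end{proof}

\subsection{Irregular varieties}
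We recall a standard positivity theorem. If $f:X\to C$ is a surjective morphism from a smooth variety to a smooth curve, then all the sheaves $R^if_*\omega_{X/C}$ are locally free and nef. This is the semipositivity theorem of Fujita and Kawamata, as extended to higher direct images by Koll\'ar \cite{Kol86}; see also \cite{Sn}.

\begin{thm}\label{thm:curve}
Let $n\ge2$ and $q\ge1$. The polynomials $P_X$ of smooth $n$-folds whose Albanese image is a curve of genus $q$ are exactly those in Proposition \ref{prop:construct}.
\end{thm}

\begin{proof}
The varieties of Proposition \ref{prop:construct} have irregularity $q$ and map onto a curve of genus $q$. All their one-forms therefore come from this curve, and their Albanese image is a curve.

Conversely, suppose that the Albanese image $C$ of $X$ is a curve. Then $C$ is smooth of genus $q=h^{1,0}(X)$ and $f:X\to C$ has connected fibres. By relative duality, $\cF_j=R^jf_*\cO_X$ is the dual of the nef bundle $R^{n-1-j}f_*\omega_{X/C}$. In particular, $\deg\cF_j\le0$, and a non-zero section of $\cF_j$ vanishes nowhere.

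Let $r_j$ be the rank of $\cF_j$ and put $a_j=h^0(\cF_j)$. Then $a_j\le r_j$, and $\cF_j$ is trivial if equality holds. By Riemann--Roch,
\[
h^1(\cF_j)=qa_j+b_{j+1},\qquad\text{where}\quad b_{j+1}=(r_j-a_j)(q-1)-\deg\cF_j.
\]
So $b_{j+1}=0$ if $a_j=r_j$, and $b_{j+1}\ge q-1$ otherwise. The Leray spectral sequence degenerates over a curve, which gives
\[
P_X=\sum_{j=0}^{n-1}\bigl((1+qt)a_jt^j+b_{j+1}t^{j+1}\bigr).
\]
Since $\cF_0=\cO_C$, we have $a_0=1$ and $b_1=0$. Since $h^1(\cO_X)=q$, we have $a_1=0$.
\end{proof}

\begin{cor}\label{cor:sharp}
Fix $n\ge2$ and $q\ge0$. Every sequence of non-negative integers $(q,h_2,\dots,h_n)$ is the sequence $(h^{1,0},\dots,h^{n,0})$ of a smooth $n$-fold if and only if $q\le2$.
\end{cor}

\begin{proof}
For $q\le2$, apply Proposition \ref{prop:construct} with $a_j=0$ and $b_p=h_p$.

For $q\ge3$, we show that $P_X\ne1+qt+t^2$. If the Albanese image is a curve, then the vanishing of the coefficient of $t^3$ in \eqref{eq:P} forces $a_2=0$. Hence $b_2=1<q-1$, contrary to Theorem \ref{thm:curve}.

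Otherwise we use a classical argument. The one-forms pulled back from any given curve form a proper subspace of $H^0(\Omega^1_X)$. There are at most countably many such subspaces, since each is determined by a subspace of $H^1(X,\Q)$. Choose $\omega$ outside all of them. By the Castelnuovo--de Franchis theorem, the kernel of $\omega\wedge(-)$ on $H^0(\Omega^1_X)$ is $\C\omega$. Thus $h^{2,0}\ge q-1\ge2$.
\end{proof}

\section{Algebra Structures}\label{sec:alg}

\subsection{Invariants of squarefree monomial algebras}
Let $Y$ be a finite set and $V$ a complex vector space with basis $(e_y)_{y\in Y}$. Let $G$ be a finite group acting on $V$ by monomial matrices whose non-zero entries are roots of unity. In particular, $G$ permutes $Y$. For $S\subset Y$, write $1_S\in\Z^Y$ for the indicator vector, and $e_S\in\bigwedge V$ for the product of the $e_y$ with $y\in S$, taken in a fixed order of $Y$.

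Let $\Delta$ be a non-empty $G$-stable family of subsets of $Y$ which is closed under passing to subsets. Let $\sigma\subset\R^Y$ be a $G$-stable rational polyhedral cone. Then
\[
R(\Delta,\sigma):=\bigoplus_{S\in\Delta,\ 1_S\in\sigma}\C e_S\ \subset\ \textstyle\bigwedge V\big/(e_S:S\notin\Delta)
\]
is a $G$-stable subalgebra, graded by $\deg e_S=|S|$.

\begin{prop}\label{prop:toric}
There are an odd integer $N$ and a smooth variety $X$ with $\sH(X)\simeq R(\Delta,\sigma)^G\langle N\rangle$.
\end{prop}

\begin{proof}
We describe the basis of $R(\Delta,\sigma)$ by linear inequalities, and assign a variety to each inequality. Let $\cL$ be the following indexed family of integral linear forms $\ell$ on $\Z^Y$, each equipped with a bound $k_\ell\ge0$:
\begin{enumerate}
\item the coordinates $\alpha_y$, with bound $1$;
\item for each subset $F\notin\Delta$, the form $\sum_{y\in F}\alpha_y$, with bound $|F|-1$;
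\item a finite $G$-stable set of forms whose non-negativity defines $\sigma$;
\item the form $c\sum_y\alpha_y$ minus the sum of all the previous forms, where the integer $c>0$ is so large that all its coefficients are non-negative.
\end{enumerate}
In (3) and (4) we take $k_\ell=\max_S\ell(1_S)$. The group $G$ permutes $\cL$ and preserves the bounds. By construction, $\sum_\ell\ell(1_S)=c|S|$, and
\begin{equation}\label{eq:ineq}
0\le\ell(1_S)\le k_\ell\ \text{ for all }\ell\in\cL\quad\Longleftrightarrow\quad S\in\Delta\text{ and }1_S\in\sigma.
\end{equation}

Choose an even integer $M\ge4$ such that the non-zero matrix entries of $G$ lie in $\mu_M$, and $M>k_\ell+|\ell(1_S)|$ for all $\ell$ and $S$. Let $Z_0\subset\PP^{M-1}$ be the Fermat hypersurface of degree $M$. Then $\sH(Z_0)=\C[z]/z^2$, where $\deg z=M-2$ is even. Scaling one coordinate gives an action of $\mu_M$ on $Z_0$, which we normalise so that $\zeta\cdot z=\zeta z$. Let $E$ be an elliptic curve and put
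\[
Z=E^Y\times\prod_{\ell\in\cL}Z_0^{k_\ell},\qquad\Sigma=\prod_{\ell\in\cL}\mathfrak S_{k_\ell}.
\]
Let $\xi_y$ be the generator of degree one of the $y$-th copy of $E$, and let $z_\ell$ be the sum of the generators of the factors of $Z_0^{k_\ell}$. Then
\[
\sH(Z)^\Sigma=\textstyle\bigwedge(\xi_y:y\in Y)\otimes\bigotimes_\ell\C[z_\ell]/(z_\ell^{k_\ell+1}).
\]

The group $\{\pm1\}^Y\times\mu_M^\cL$ acts on $Z$, with each $\mu_M$ acting diagonally on the corresponding $Z_0^{k_\ell}$. This action commutes with $\Sigma$. Let $D$ be the annihilator of the subgroup of characters
\[
\bigl\{\bigl(\alpha\bmod2,\ (\ell(\alpha)\bmod M)_\ell\bigr):\alpha\in\Z^Y\bigr\}.
\]
A non-zero monomial $\xi_{S'}\prod z_\ell^{n_\ell}$ is $D$-invariant if and only if there is an $\alpha$ with $1_{S'}\equiv\alpha\bmod2$ and $n_\ell\equiv\ell(\alpha)\bmod M$ for all $\ell$. The forms in (1) then give $\alpha\equiv1_S\bmod M$ for some $S$. Since $M$ is even, we get $S'=S$, and since $M$ is large, we get $n_\ell=\ell(1_S)$. By \eqref{eq:ineq}, the algebra $\sH(Z)^{\Sigma\times D}$ has the basis
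\[
\tilde e_S=\xi_S\prod_\ell z_\ell^{\ell(1_S)},\qquad S\in\Delta,\ 1_S\in\sigma.
\]
These elements multiply in the same way as the $e_S$, and $\deg\tilde e_S=N|S|$ for the odd number $N=1+c(M-2)$.

It remains to lift the action of $G$. Write $g\in G$ as a product of a permutation of $Y$ and a diagonal matrix $(\zeta_y)$. The permutation acts on $Z$ through its action on the index sets $Y$ and $\cL$. We let $\zeta_y$ act on the copy of $Z_0$ attached to the coordinate $\alpha_y$ in (1). This defines an action of $G$ on $Z$ which normalises $\Sigma\times D$, and $e_S\mapsto\tilde e_S$ is $G$-equivariant. Now apply \eqref{eq:inv} to $\Gamma=(\Sigma\times D)\rtimes G$.
\end{proof}

\subsection{Imposing linear relations}
\begin{dfn}\label{dfn:am}
Let $A$ be a finite-dimensional quotient of a free graded-commutative algebra, on generators $x_1,\dots,x_r$ of positive degree, by an ideal generated by monomials of length at least two. Call a monomial which is non-zero in $A$ \emph{maximal} if it has length at least two and is annihilated by every $x_a$. An \emph{almost monomial algebra} is a quotient $A/K$, where $K$ is a graded subspace of the span of the maximal monomials.
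\end{dfn}

Such a subspace $K$ is automatically an ideal. Every graded algebra with $B_+^3=0$ is almost monomial: choose minimal generators, and let $A$ be the quotient by all monomials of length three.

We will write an almost monomial algebra as $R(\Delta,\sigma)^G$. As in the orbit algebras of Cameron \cite{Cam}, the structure constants count decompositions of a finite set into subsets of given types. We prescribe these decompositions first, and then use Theorem \ref{thm:herwig} to find the group.

\begin{thm}\label{thm:alg}
Let $B$ be an almost monomial algebra over a cyclotomic field. There are an odd integer $N$ and a smooth variety $X$ with $\sH(X)\simeq B_\C\langle N\rangle$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:toric}, it suffices to find $G$, $\Delta$, $\sigma$ and an odd $d$ with $R(\Delta,\sigma)^G\simeq B_\C\langle d\rangle$. Let the ground field be $\Q(\zeta)$, where $\zeta$ is a root of unity of even order $k$. We write monomials as $\mu=x_1^{n_1}\cdots x_r^{n_r}$ and put $\mu!=\prod n_a!$.

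\smallskip
\emph{Step 1: the decompositions.}
Let $\mathcal N$ be the set of non-constant monomials which are non-zero in $A$ and not maximal. It contains every $x_a$. Let $\mathcal W$ be a homogeneous basis of the span of the maximal monomials in $B$. Then $\mathcal N\sqcup\mathcal W$ is a basis of $B_+$.

Write $\mu=\sum_{w\in\mathcal W}c_{\mu w}w$ for each maximal $\mu$. After rescaling $\mathcal W$, we have $c_{\mu w}/\mu!\in\Z[\zeta]$. This number is then a sum of $k$-th roots of unity, because $k$ is even. So for each $w$ we can choose a finite non-empty family $(\mu_e,\theta_e)_{e\in E_w}$ of maximal monomials of degree $\deg w$ and $k$-th roots of unity such that
\begin{equation}\label{eq:const}
c_{\mu w}=\mu!\sum_{e\in E_w,\ \mu_e=\mu}\theta_e.
\end{equation}
For $\nu\in\mathcal N$, let $E_\nu$ index the single pair $(\nu,1)$.

Let $d$ be a large odd integer. For each $b\in\mathcal N\sqcup\mathcal W$, take a set $T_b$ of size $d\deg b$. For each $e\in E_b$, write $\mu_e=x_{a_1}\cdots x_{a_s}$ with $a_1\le\dots\le a_s$, and choose a partition
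\[
T_b=P_{e,1}\sqcup\dots\sqcup P_{e,s},\qquad|P_{e,i}|=d\deg x_{a_i}.
\]
We call $P_{e,i}$ a \emph{part of type $a_i$}. We require the partitions of $T_b$ to be \emph{independent}: whenever one part is chosen from each partition, the chosen parts have a common point. For large $d$ this is possible. Indeed, first assign one point to each such choice, and then distribute the remaining points in each partition so as to obtain the required sizes.

Put $Y_0=\bigsqcup_bT_b$, and let $\Omega_0\subset\C^{Y_0}$ be the set of vectors $\zeta^je_y$. A \emph{framing} of $S\subset Y_0$ is a tuple $(v_1,\dots,v_{|S|})$ in $\Omega_0$ with one entry over each point of $S$. It determines an element $m_S=v_1\wedge\dots\wedge v_{|S|}$. Choose framings of the parts and of the $T_b$ such that
\begin{equation}\label{eq:phase}
m_{P_{e,1}}\wedge\dots\wedge m_{P_{e,s}}=\theta_e\,m_{T_b}\qquad(e\in E_b).
\end{equation}
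For $b\in\mathcal W$, this is achieved by rescaling one vector in one part of each partition; different partitions have no part in common, by independence. For $b\in\mathcal N$, we frame $T_b$ by concatenating the framings of its parts.

\smallskip
\emph{Step 2: the group.}
For $v\in\Omega_0$ put $\hat v=(v,\zeta v,\dots,\zeta^{k-1}v)$. The \emph{code} of a framing $(v_1,v_2,\dots)$ is the concatenation $(\hat v_1,\hat v_2,\dots)$. Make $\Omega_0$ into a relational structure as follows. For each generator $x_a$ there is a relation consisting of the codes of the parts of type $a$. For each $w\in\mathcal W$ there is a relation consisting of the code of $T_w$ alone.

Let $\Omega\supset\Omega_0$ be given by Theorem \ref{thm:herwig}, and put $G=\operatorname{Aut}(\Omega)$. Let $\hat Y\subset\Omega^k$ be the set of all $G$-translates of the tuples $\hat v$. The cyclic shift $\tau$ generates a free action of $\Z/k$ on $\hat Y$ which commutes with $G$. Put
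\[
Y=\hat Y/\langle\tau\rangle,\qquad V=\C[\hat Y]/(\tau u-\zeta u:u\in\hat Y).
\]
Then $G$ acts on $V$ by monomial matrices with entries in $\mu_k\cup\{0\}$. The map $v\mapsto\hat v$ gives inclusions $Y_0\subset Y$ and $\C^{Y_0}\subset V$. Since the structure on $\Omega_0$ is induced from $\Omega$, we have the following property.
\begin{itemize}
\item[$(*)$] If $g\in G$ maps a part $P$ into $Y_0$, then $gP$ is a part of the same type and $g\,m_P=m_{gP}$. If $g$ maps $T_w$ into $Y_0$, where $w\in\mathcal W$, then $gT_w=T_w$ and $g\,m_{T_w}=m_{T_w}$.
\end{itemize}
Let $\Delta$ consist of the empty set and all subsets of $G$-translates of the $T_b$. Let $\sigma$ be the cone generated by the indicator vectors of the $G$-translates of the parts.

\smallskip
\emph{Step 3: the invariants.}
Let $S\in\Delta$ be non-empty with $1_S\in\sigma$. We claim that $S$ is a translate of some $T_b$.

We may assume that $S\subset T_{b'}$ for some $b'$. Write $1_S$ as a positive combination of generators of $\sigma$. The sets which occur lie in $S$, so they are parts of $T_{b'}$ by $(*)$. Thus $1_S=\sum_{e\in E_{b'}}\psi_e$, where $\psi_e$ is constant on the parts of the $e$-th partition. If two of the $\psi_e$ were non-constant on $T_{b'}$, then by independence their total would take at least three values. Hence $S$ is a union of parts of a single partition $e$.

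If $S=T_{b'}$ we are done. Otherwise the types of these parts form a proper divisor $\nu$ of $\mu_e$, and $\nu\in\mathcal N$. By independence, $S$ contains no part of any other partition. So the only tuples of our relations supported over $S$ are the codes of its constituent parts. Matching their framings with those of the parts of $T_\nu$ gives an isomorphism of induced substructures of $\Omega_0$. It extends to an element of $G$, which proves the claim.

By $(*)$, the sets $T_b$ lie in distinct orbits. Moreover, the stabiliser of $T_b$ fixes $m_{T_b}$. For $b\in\mathcal W$ this is part of $(*)$. For $b\in\mathcal N$, the stabiliser permutes factors $m_P$ of the same type. A type can only be repeated if its generator has even degree, and then these factors commute.

It follows that $R(\Delta,\sigma)^G$ has a basis consisting of $1$ and the elements
\[
[b]:=\text{the sum of the distinct $G$-translates of }m_{T_b},\qquad b\in\mathcal N\sqcup\mathcal W,
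\]
and $\deg[b]=d\deg b$.

\smallskip
\emph{Step 4: the multiplication.}
Since $d$ is odd, $x_a\mapsto[x_a]$ defines a homomorphism $\varphi$ from the free graded-commutative algebra to $R(\Delta,\sigma)^G$. By Step 3 and $(*)$, the terms of $[x_a]$ supported in $T_b$ are exactly the $m_P$, where $P$ is a part of $T_b$ of type $a$. Disjoint parts of $T_b$ belong to the same partition, by independence. So \eqref{eq:phase} shows that, for every non-constant monomial $\mu$,
\[
\varphi(\mu)=\sum_b\Bigl(\mu!\sum_{e\in E_b,\ \mu_e=\mu}\theta_e\Bigr)[b].
\]
This is zero if $\mu$ vanishes in $A$. It is $\mu!\,[\mu]$ if $\mu\in\mathcal N$. By \eqref{eq:const}, it is $\sum_wc_{\mu w}[w]$ if $\mu$ is maximal. Therefore $\varphi$ factors through $B_\C$, where it sends $\nu\in\mathcal N$ to $\nu!\,[\nu]$ and $w\in\mathcal W$ to $[w]$. It is the required isomorphism.
\end{proof}

\begin{rmk}
The rescaling cannot be omitted. The algebra with Hilbert series $1+3t+t^2$ and $B_+^2=0$ is monomial, but the proof of Corollary \ref{cor:sharp} shows that it is not of the form $\sH(X)$.
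\end{rmk}

\subsection{Fields of definition}
Some restriction on the ground field in Theorem \ref{thm:alg} is necessary. We show this with the standard construction of CM points, which goes back to Mumford \cite{Mum}.

\begin{thm}\label{thm:CM}
For every smooth projective variety $X$, the graded algebra $\sH(X)$ is defined over a CM number field.
\end{thm}

\begin{proof}
Let $h:U(1)\to\operatorname{GL}(H^*(X,\R))$ act by $z^{p-q}$ on $H^{p,q}$. Let $M$ be the Hodge group, that is, the smallest algebraic $\Q$-subgroup whose real points contain the image of $h$. It is connected and reductive, acts by graded algebra automorphisms, and preserves a rational polarisation of each $H^p(X,\Q)$.

Let $T_1$ be a maximal torus of $M_\R$ containing the image of $h$. It commutes with $h$ and preserves the polarisations, so it preserves the Hodge metric. Hence $T_1(\R)$ is compact. Approximate a regular element of $\operatorname{Lie}T_1$ by a rational element of $\operatorname{Lie}M$. Its centraliser is a maximal $\Q$-torus $T$ with $T_\R=gT_1g^{-1}$ for some $g\in M(\R)$.

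Let $L\subset\C$ be the splitting field of $T$. Since $T(\R)$ is compact, complex conjugation acts by $-1$ on the character group, so it is central in $\operatorname{Gal}(L/\Q)$. Thus $L(i)$ is a CM field. The subspace $gH^{0,p}\subset H^p(X,\C)$ is an eigenspace of $ghg^{-1}$. It is therefore a sum of weight spaces of $T$, and so is defined over $L$. Finally, $g$ restricts to an isomorphism of graded algebras $\sH(X)\simeq\bigoplus_pgH^{0,p}$.
\end{proof}

\begin{cor}\label{cor:murphy}
For a smooth variety $X$ and integers $p,m\ge1$, consider the closed subscheme
\[
V_{p,m}(X)=\{[\omega]:\omega^m=0\}\subset\PP H^0(X,\Omega_X^p).
\]
Every closed subscheme of a projective space which is defined over a cyclotomic field is projectively equivalent to some $V_{p,m}(X)$. Conversely, every $V_{p,m}(X)$ is defined over a CM field.
\end{cor}

\begin{proof}
The algebra of holomorphic forms on $X$ is isomorphic to $\sH$ of the conjugate variety, so the second statement follows from Theorem \ref{thm:CM}.

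For the first, let the subscheme of $\PP(U)$ be cut out by a subspace $J\subset\operatorname{Sym}^mU^*$, where $m\ge2$. Put $U$ in degree two and let
\[
B=\operatorname{Sym}U\big/\bigl(J^\perp+\operatorname{Sym}^{>m}U\bigr).
\]
This algebra is almost monomial, and the equations $u^m=0$ in $B$ are the equations $f(u)=0$ for $f\in J$. Now apply Theorem \ref{thm:alg}.
\end{proof}

A real subfield of a CM field is totally real. So if $J$ is spanned by the equation of a plane cubic with $j=\sqrt[3]2$, then the algebra $B$ in this proof is almost monomial over a number field, but no rescaling of it is of the form $\sH(X)$.

\subsection{A remark on the general case}\label{sec:open}
In Albanese dimension at least two, Proposition \ref{prop:construct} does not account for all Hodge numbers; abelian threefolds are an example. We do not know the complete list.

For algebras, there are two gaps between Theorems \ref{thm:alg} and \ref{thm:CM}. First, the structure constants in our construction are sums of roots of unity, so it does not reach non-abelian CM fields. Second, Step 3 uses that the proper divisors of the monomials $\mu_e$ satisfy no relations, so it does not allow linear relations among non-maximal monomials. We do not know whether every graded algebra over a CM field, or even over $\Q$, is an algebra of holomorphic forms after rescaling.

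\end{document}
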